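\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\mods}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\def\defined#1{\textbf{#1}}

\theoremstyle{definition}
\newtheorem{mydef}{Definition}
\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}[mydef]{Theorem}
\newtheorem{proposition}[mydef]{Proposition}
\newtheorem{lemma}[mydef]{Lemma}
\theoremstyle{remark}
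\newtheorem{example}[mydef]{Example}
\newtheorem*{remark}{Remark}

\title{Wild algebras and a non-sofic division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, over every field of characteristic zero, a finitely generated division algebra which is not linear sofic. The obstruction is a rank inequality for a single linear matrix pencil, valid over all fields of characteristic zero but false over this division algebra. It follows that Elek's analogue of the Connes embedding problem for the rank spectrum has a negative answer for every wild quiver in characteristic zero. Over an algebraically closed field of characteristic zero, a finite dimensional algebra is tame if and only if all of its generic modules are limits of finite dimensional modules in the rank spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Hyperfinite families of modules and amenable representation type arose in \cite{Ele17} as part of a limit theory for representations. In this theory, a representation is recorded by the normalised ranks of all matrices over the algebra. We use the following terminology.

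\begin{mydef} \label{def:Approximable}
Let $k$ be a field, $A$ a $k$-algebra and $D$ a division $k$-algebra. Let $M \neq 0$ be an $A$-$D$-bimodule of finite dimension over $D$. The \defined{rank function} of $M$ assigns to a matrix $X \in \Mat_{a \times b}(A)$ the number
\[ \rk_M(X) = \frac{\dim_D (X \cdot M^b)}{\dim_D M}. \]
The case $D = k$ gives the rank functions of the finite dimensional modules. We call $\rk_M$ \defined{approximable} if it lies in the closure of these under pointwise convergence.

An algebra is \defined{linear sofic} over a field $K$ if it embeds into a rank ultraproduct
\[ \prod\nolimits_n \Mat_{d_n}(K) \Big/ \Big\{ (Y_n) \colon \lim\nolimits_\omega \rk (Y_n)/d_n = 0 \Big\}, \]
where $\omega$ is an ultrafilter.
\end{mydef}

The functions $\rk_M$ are points of Elek's rank spectrum. Each generic module, that is, each infinite dimensional indecomposable module of finite length over its endomorphism ring, defines such a point, with lengths in place of dimensions.

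Elek asks whether every point of the rank spectrum of a finite dimensional algebra is a limit of finite dimensional modules, and compares this with the Connes embedding problem \cite[Question~1]{Ele17}. He also records the open question of whether there is a skew field which is not sofic \cite[Section~5]{Ele17}. His base field is finite. Linear soficity over $\C$ was introduced in \cite{AP17}.

Amenable skew fields and the free skew field are sofic, see \cite[Section~5]{Ele17} and, for recent work on the amenable case, \cite{Bac26}. Algebras which are not stably finite are never linear sofic, and Greenfeld \cite{Gre22} found a stably finite algebra which is not linear sofic. To our knowledge, no such division algebra was known. For path algebras, Eckert showed that extended Dynkin quivers are of amenable type while wild quivers are not \cite{Eck18,Eck20}. So some limits of modules over a wild quiver are not limits of hyperfinite families. We show that wild algebras also have generic modules which are not limits of any family.

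\begin{maintheorem}
Let $k$ be a field of characteristic zero. There is a division $k$-algebra, finitely generated as a division algebra, which is not linear sofic over any field of characteristic zero.

Moreover, the path algebra $kQ$ of any wild acyclic quiver has a generic module whose rank function is not approximable. If $k$ is algebraically closed, then a finite dimensional $k$-algebra is tame if and only if the rank functions of all its generic modules are approximable.
\end{maintheorem}

This answers both questions in characteristic zero. Our method does not settle them in positive characteristic, and in particular not over finite fields. Everything rests on the following statement about one linear pencil.

\begin{theorem} \label{thm:Pencil}
For every $0 < \varepsilon < 1$ there are integers $m, N \geq 1$ and matrices $E_0, \dots, E_m \in \Mat_N(\Q)$ with the following properties.
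\begin{enumerate}
\item For all matrices $Y_0, \dots, Y_m$ of a common size over a field of characteristic zero,
\[ \rk \Big( \sum_{l=0}^m E_l \otimes Y_l \Big) \geq \frac{N}{4} \, \rk Y_0. \]
\item For every field $k$ of characteristic zero there are a division $k$-algebra $D$ and elements $x_1, \dots, x_m \in D$ with
\[ \rk_D \Big( E_0 + \sum_{l=1}^m E_l x_l \Big) \leq \varepsilon N. \]
\end{enumerate}
\end{theorem}

The two properties come from two different places of $\Q$. The first follows from a congruence satisfied by the $E_l$ modulo a prime, by means of lattices in finite dimensional vector spaces. The second follows from a spectral gap of the $E_l$ as real matrices, which makes a certain system of linear equations over a skew field consistent. Weak approximation provides rational matrices satisfying both conditions.

In Section~\ref{section:Inequalities}, we explain how a rank inequality obstructs soficity and approximability. The inequality itself is proved in Section~\ref{section:Fields}. Section~\ref{section:Expanders} contains two lemmas on expanders, which are used in Section~\ref{section:DivisionAlgebra} to construct the division algebra. The statements on tame and wild algebras are deduced in Section~\ref{section:Wild}.

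\section{Rank inequalities and soficity} \label{section:Inequalities}

From now on, $k$ is a field of characteristic zero. It acts centrally on all bimodules. For matrices $E_0, \dots, E_m \in \Mat_N(\Q)$ and a tuple $Y = (Y_0, \dots, Y_m)$ of matrices of a common size, we write
\[ E(Y) = \sum_{l=0}^m E_l \otimes Y_l. \]
In this section, we assume that $c > 0$ is such that
\begin{equation} \label{eq:Inequality} \rk E(Y) \geq c \, \rk Y_0 \end{equation}
for all tuples $Y$ over fields of characteristic zero. We also assume that $D$ is a division $k$-algebra containing a tuple $x = (x_0, \dots, x_m)$ with
\begin{equation} \label{eq:Violation} x_0 = 1 \quad \text{and} \quad \rk_D E(x) < c. \end{equation}
Recall that the rank of a matrix does not change under an extension of division rings.

\begin{proposition} \label{prop:NotSofic}
The algebra $D$ is not linear sofic over any field of characteristic zero.
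\begin{proof}
Let $\varphi$ be an injective ring homomorphism from $D$ to a rank ultraproduct over such a field, and let $\rk_\omega$ be the ultralimit of the normalised ranks. Then $\varphi$ is $\Q$-linear and $\delta = \rk_\omega \varphi(1)$ is positive. Every matrix $X$ over $D$ can be brought to the form $\left(\begin{smallmatrix} 1 & 0 \\ 0 & 0 \end{smallmatrix}\right)$ by invertible matrices, so $\rk_\omega \varphi(X) = \delta \rk_D X$. Choose sequences of matrices representing the $\varphi(x_l)$, apply \eqref{eq:Inequality} to them and take the ultralimit. This gives $\delta \rk_D E(x) \geq c \delta$, contrary to \eqref{eq:Violation}.
\end{proof}
\end{proposition}

\begin{proposition} \label{prop:NotApproximable}
Let $A$ be a finite dimensional $k$-algebra and $M$ an $A$-$D$-bimodule of finite dimension over $D$. If $M$ is indecomposable as an $A$-module, then it is generic and $\rk_M$ is not approximable.
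\begin{proof}
By Proposition~\ref{prop:NotSofic}, the algebra $D$, and hence $M$, is infinite dimensional over $k$. Let $R = \End_A(M)$ act on the right, so that $D \subseteq R$. Then $M$ has finite length over $R$, so it is generic and $R$ is local \cite[Section~4]{CB92}. The residue division ring $\Delta$ of $R$ contains $D$. Lengths of $R$-subquotients of $M^b$ are proportional to their dimensions over $D$, so both give the same rank function.

Choose $v \in M$ generating a simple $R$-submodule $vR \cong \Delta$, and put $v_l = v x_l$. The $A$-module $M$ is the directed union of its finite dimensional submodules $Z$ containing $v_0, \dots, v_m$. The images of the maps
\[ \Hom_A(Z,M) \to M^{m+1}, \quad h \mapsto (h(v_0), \dots, h(v_m)), \]
form a decreasing system of finite dimensional $D$-spaces. They are therefore equal to a fixed space $\Gamma$ for all large $Z$. Now $R = \varprojlim \Hom_A(Z,M)$, and inverse limits are exact on systems of finite dimensional $D$-spaces. Hence $R$ maps onto $\Gamma$, that is,
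\[ \Gamma = \{ (v x_0 a, \dots, v x_m a) \colon a \in \Delta \}. \]

Fix such a large $Z$. For an $A$-module $L$, define $f_l \colon \Hom_A(Z,L) \to L$ by $f_l(h) = h(v_l)$, and put
\[ \alpha(L) = \dim \im f_0, \qquad \beta(L) = \dim \im \Big( \sum_{l=0}^m E_l \otimes f_l \Big). \]
Here dimensions are taken over $k$ if $L$ is finite dimensional, and over $D$ if $L = M$. In the first case, \eqref{eq:Inequality} gives $\beta(L) \geq c \alpha(L)$. For $L = M$, the description of $\Gamma$ identifies the two images with $\Delta$ and $E(x) \Delta^N$. Thus
\[ \beta(M) = \rk_D E(x) \cdot \alpha(M) < c \alpha(M). \]

Choose a finite presentation of $Z$ with $v_0, \dots, v_m$ among the generators. It identifies $\Hom_A(Z,L)$ with the kernel of a fixed matrix over $A$ acting on some $L^b$, and the $f_l$ with coordinate projections. The rank of a matrix $X'$ on the kernel of a matrix $X$ is $\rk \left(\begin{smallmatrix} X \\ X' \end{smallmatrix}\right) - \rk X$. So $(\beta(L) - c \alpha(L))/\dim L$ is a fixed linear combination of finitely many values of $\rk_L$. It is non-negative for all finite dimensional $L \neq 0$ and negative for $M$, which proves the claim.
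\end{proof}
\end{proposition}

\section{Ranks over fields} \label{section:Fields}

Fix $m \geq 1$, put $s = 3(m+1)$ and choose a prime $p \geq s$. Let
\[ S = \{0, 1, \dots, s-1\}^{m+1}, \]
which we also regard as a subset of $\F_p^{m+1}$. We first work in characteristic $p$. The next two lemmas are an averaged form of the comparison between commutative and non-commutative rank in \cite{FR04}.

\begin{lemma} \label{lemma:Line}
Let $B, B'$ be $d \times d$ matrices over a field $\kappa$. For $t \in \kappa$, let $\rho(t)$ be the rank of the map $\ker (B + tB') \to \coker (B + tB')$ induced by $B'$. Then $\sum_{t \in \kappa} \rho(t) \leq d$.
\begin{proof}
Let $g$ be the rank of $B + TB'$ over $\kappa(T)$. Fix $t$ and put $a = \rk (B + tB')$. In suitable bases, $B + tB' = \left(\begin{smallmatrix} 1_a & 0 \\ 0 & 0 \end{smallmatrix}\right)$, and the lower right block of $B'$ is $\left(\begin{smallmatrix} 1_{\rho(t)} & 0 \\ 0 & 0 \end{smallmatrix}\right)$. The leading minor of size $a + \rho(t)$ of $B + TB'$ then has lowest term $(T-t)^{\rho(t)}$, so it is non-zero. Hence $\rho(t) \leq g - \rk(B + tB')$.

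On the other hand, a non-zero minor of size $g$ has degree at most $g$, and it vanishes at each $t$ to order at least $g - \rk(B + tB')$. Summing over $t$ gives the claim.
\end{proof}
\end{lemma}

A tuple $(B_0, \dots, B_m)$ of $d \times d$ matrices over $\kappa$ is \defined{semistable} if $\dim \sum_l B_l X \geq \dim X$ for all subspaces $X \subseteq \kappa^d$.

\begin{lemma} \label{lemma:Grid}
Let $(B_0, \dots, B_m)$ be a semistable tuple of $d \times d$ matrices over a field of characteristic $p$. Then the average of the ranks of $B(a) = \sum_l a_l B_l$ over $a \in S$ is at least $d/3$.
\begin{proof}
Let $\rho_l(a)$ be the rank of the map $\ker B(a) \to \coker B(a)$ induced by $B_l$, and let $X$ be the common kernel of these $m+1$ maps. All $B_l$ send $X$ into $\im B(a)$, so semistability yields
\[ \rk B(a) \geq \dim X \geq d - \rk B(a) - \sum_{l=0}^m \rho_l(a). \]
Apply Lemma~\ref{lemma:Line} to the lines in the $l$-th coordinate direction. It shows that the average of $\rho_l$ over $S$ is at most $d/s$. So the average of $2 \rk B(a)$ is at least $d - (m+1)d/s = 2d/3$.
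\end{proof}
\end{lemma}

For $N \geq 4|S|$, choose $a^{(1)}, \dots, a^{(N)} \in S$ such that each point of $S$ occurs at least $\lfloor N/|S| \rfloor$ times. Let $H_l \in \Mat_N(\Z)$ be the diagonal matrix with entries $a^{(1)}_l, \dots, a^{(N)}_l$. We pass to characteristic zero by Langton's method of semistable reduction \cite{Lan75}, which is very simple in this setting.

\begin{proposition} \label{prop:FieldBound}
Let $E_0, \dots, E_m \in \Mat_N(\Z_{(p)})$ satisfy $E_l \equiv H_l \pmod p$ for all $l$. Then \eqref{eq:Inequality} holds with $c = N/4$.
\begin{proof}
Let $Y$ be a tuple over a field of characteristic zero, and $d = \rk Y_0 > 0$. Multiplying all $Y_l$ by the same matrices on the left and on the right does not increase $\rk E(Y)$. We may thus assume that the $Y_l$ are $d \times d$ matrices and that $Y_0$ is invertible.

As $\Q_p$ has infinite transcendence degree over $\Q$, the field generated by the entries embeds into a finite extension $K$ of $\Q_p$. Let $\mathcal{O}$ be the valuation ring of $K$, with uniformiser $\pi$ and residue field $\kappa$. Consider the tuples $(g Y_l h)_l$, for $g, h \in \GL_d(K)$, having all entries in $\mathcal{O}$. Replace $Y$ by one of these for which $\det (g Y_0 h)$ has the least valuation.

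We claim that the reduction $B$ of $Y$ modulo $\pi$ is semistable. Otherwise, after changing bases over $\mathcal{O}$, there are $b < a$ such that each $B_l$ maps the span of the first $a$ basis vectors into the span of the first $b$ basis vectors. Divide the first $a$ columns of each $Y_l$ by $\pi$ and multiply the first $b$ rows by $\pi$. The entries stay in $\mathcal{O}$, while the valuation of $\det Y_0$ drops by $a - b$. This contradicts the choice of $Y$.

The reduction of $E(Y)$ is the direct sum of the matrices $B(a^{(i)})$. Hence, by Lemma~\ref{lemma:Grid},
\[ \rk E(Y) \geq \sum_{i=1}^N \rk B(a^{(i)}) \geq \lfloor N/|S| \rfloor \, |S| \, \frac{d}{3} \geq \frac{3N}{4} \cdot \frac{d}{3}. \qedhere \]
\end{proof}
\end{proposition}

\section{Expanders} \label{section:Expanders}

We equip $\Mat_N(\C)$ with the Hilbert--Schmidt norm. For real matrices $E_1, \dots, E_m$, consider the operators
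\[ \Phi(X) = \frac{1}{m} \sum_{l=1}^m E_l X E_l^* \quad \text{and} \quad \Phi_0(X) = \frac{\tr X}{N} \cdot 1 \]
on this Hilbert space. We call the tuple \defined{$\lambda$-mixing} if $\| \Phi - \Phi_0 \| < \lambda$. This is an open condition on the tuple.

The following is the known construction of dimension expanders and quantum expanders from property~(T), see \cite{LZ08,Har08}. Expanders of this kind give non-hyperfinite families of Kronecker modules in \cite{Eck20}.

\begin{lemma} \label{lemma:ExistenceMixing}
For every $\lambda > 0$ there is an $m$ such that $\lambda$-mixing $m$-tuples in $\Mat_N(\R)$ exist for arbitrarily large $N$.
\begin{proof}
The group $\SL_3(\Z)$ has property~(T) \cite{BHV08}. So if $\Sigma$ is a finite symmetric generating set containing $1$, there is $\theta < 1$ such that averaging over $\Sigma$ has norm at most $\theta$ in every unitary representation without non-zero invariant vectors. Choose $n$ with $\theta^n < \lambda$, and list the $m = |\Sigma|^n$ products of $n$ elements of $\Sigma$ as $g_1, \dots, g_m$.

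For each prime $\ell$, the group acts doubly transitively on the projective plane over $\F_\ell$. The real functions with sum zero therefore form an absolutely irreducible orthogonal representation of dimension $N = \ell^2 + \ell$. Let $E_l$ be the matrix of $g_l$ in an orthonormal basis. By Schur's lemma, conjugation has no non-zero invariant vector among the matrices of trace zero, so $\Phi$ has norm at most $\theta^n$ on these. Finally, $\Phi_0$ vanishes on these matrices and agrees with $\Phi$ on the scalars.
\end{proof}
\end{lemma}

We need a mixing lemma with coefficients in an auxiliary vector space $V$. Some hypothesis beyond a bound on dimensions is necessary, since $\C^N \otimes W$ and $\C^N \otimes W^\perp$ are orthogonal for every pencil. We write elements of $\C^N \otimes V$ as $u = (u_1, \dots, u_N)$ with $u_i \in V$.

\begin{lemma} \label{lemma:Mixing}
Let $E_1, \dots, E_m$ be $\lambda$-mixing and $r > \lambda N$. Let $V \neq 0$ be a finite dimensional complex vector space, and let $U \subseteq \C^N \otimes V$ and $U' \subseteq \C^N \otimes V^*$ be subspaces. Assume that
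\begin{enumerate}
\item $\dim U \geq r \dim V$, and
\item for each subspace $W \subseteq V$, the image of $U'$ in $\C^N \otimes W^*$ has dimension at least $r \dim W$.
\end{enumerate}
Then $\sum_{i,j} (E_l)_{ij} \, u'_j(u_i) \neq 0$ for some $u \in U$, $u' \in U'$ and $1 \leq l \leq m$.
\begin{proof}
Suppose that all these sums vanish. Among the non-zero subspaces $W \subseteq V$ maximising
\[ \mu = \frac{\dim \big( U \cap (\C^N \otimes W) \big)}{\dim W}, \]
choose one of least dimension. Put $U_0 = U \cap (\C^N \otimes W)$ and $w = \dim W$. By (1), we have $\mu \geq r$.

The coordinate maps $\varphi_1, \dots, \varphi_N \colon U_0 \to W$ form a representation of the $N$-Kronecker quiver. By the choice of $W$, each proper non-zero subrepresentation $(U_1, W_1)$ satisfies $\dim U_1 < \mu \dim W_1$. So the representation is stable, and King's theorem \cite[Proposition~6.5]{Kin94} provides Hermitian inner products on $U_0$ and $W$ such that
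\[ \sum_i \varphi_i^* \varphi_i = 1_{U_0} \quad \text{and} \quad \sum_i \varphi_i \varphi_i^* = \mu \cdot 1_W. \]
The first equation says that $U_0 \to \C^N \otimes W$ is an isometry. The second then says that the orthogonal projection $\Pi$ onto $U_0$ has partial trace $\mu \cdot 1_W$ over $\C^N$.

Identify $W^*$ antilinearly with $W$, using the inner product. The image of $U'$ in $\C^N \otimes W^*$ becomes a subspace $\widetilde{U} \subseteq \C^N \otimes W$, and $\dim \widetilde{U} \geq rw$ by (2). Let $\widetilde{\Pi}$ be the orthogonal projection onto it. As the $E_l$ are real, our assumption implies that $(E_l \otimes 1) \widetilde{U}$ is orthogonal to $U_0$ for all $l$. Therefore
\[ \tr \big( \Pi \cdot (\Phi \otimes \id)(\widetilde{\Pi}) \big) = 0, \quad \text{whereas} \quad \tr \big( \Pi \cdot (\Phi_0 \otimes \id)(\widetilde{\Pi}) \big) = \frac{\mu}{N} \dim \widetilde{U}. \]
The operator $(\Phi - \Phi_0) \otimes \id$ on the Hilbert space $\Mat_N(\C) \otimes \End(W)$ has norm less than $\lambda$. So the Cauchy--Schwarz inequality gives
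\[ \frac{\mu}{N} \dim \widetilde{U} \leq \lambda \sqrt{\mu w \cdot \dim \widetilde{U}}. \]
It follows that $r^2 \leq \mu \dim \widetilde{U} / w \leq \lambda^2 N^2$, a contradiction.
\end{proof}
\end{lemma}

\section{The division algebra} \label{section:DivisionAlgebra}

Fix integers $1 \leq r \leq N$. Let $G$ be the free group on the set
\[ T = \{ t_{ib} \colon 1 \leq i \leq N, \ 1 \leq b \leq r \}, \]
and choose a total order on $G$ which is invariant under left and right multiplication. The formal series $\sum_{g \in G} a(g) g$ with coefficients in $k$ and well-ordered support form the Malcev--Neumann division algebra $D_0 = k((G))$, see \cite[Section~2.4]{Coh95}. The least element of the support of a non-zero series is its \defined{leading monomial}. Put
\begin{align*}
C &= \Big\{ y \in D_0^{1 \times N} \colon \sum\nolimits_i y_i t_{ib} = 0 \text{ for } 1 \leq b \leq r \Big\}, \\
C' &= \Big\{ z \in D_0^{N \times 1} \colon \sum\nolimits_j t_{jb} z_j = 0 \text{ for } 1 \leq b \leq r \Big\}.
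\end{align*}
These are a left and a right $D_0$-space, respectively, each of dimension at least $N - r$. The next lemma is where the non-amenability of $G$ enters.

\begin{lemma} \label{lemma:Spread}
Let $\mathcal{Y}$ be a finite dimensional $k$-subspace of $C$ or of $C'$. Then the entries of the vectors in $\mathcal{Y}$ span a $k$-subspace $L \subseteq D_0$ of dimension at least $r \dim_k \mathcal{Y}$.
\begin{proof}
By symmetry, we may assume that $\mathcal{Y} \subseteq C$. Let $\Lambda$ be the set of leading monomials of the non-zero elements of $L$, so that $|\Lambda| = \dim_k L$.

Form the bipartite graph on the disjoint union of $\Lambda$ and $\Lambda T$ which joins $g$ to $gt$ for all $g \in \Lambda$ and $t \in T$. A cycle would give a non-empty reduced word in $T$ equal to $1$. So the graph is a forest, and $|\Lambda| |T| \leq |\Lambda| + |\Lambda T|$.

Every element of $\Lambda T$ is a leading monomial of an element in the image of the multiplication map $L \otimes_k kT \to D_0$. The kernel of this map thus has dimension at most $|\Lambda| |T| - |\Lambda T| \leq \dim_k L$. By the definition of $C$, it contains the image of the injective map
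\[ \mathcal{Y}^r \to L \otimes_k kT, \quad (y^{(1)}, \dots, y^{(r)}) \mapsto \sum_{i,b} y^{(b)}_i \otimes t_{ib}. \qedhere \]
\end{proof}
\end{lemma}

We regard $C \otimes_k C'$ and $D_0 \otimes_k D_0$ as $D_0$-bimodules by the outer actions. A matrix $E_l \in \Mat_N(\Q)$ defines the bimodule homomorphism
\[ \psi_l \colon C \otimes_k C' \to D_0 \otimes_k D_0, \quad y \otimes z \mapsto \sum_{i,j} (E_l)_{ij} \, y_i \otimes z_j. \]

\begin{lemma} \label{lemma:Injective}
If $E_1, \dots, E_m \in \Mat_N(\Q)$ are $\lambda$-mixing and $r > \lambda N$, then $\psi_1, \dots, \psi_m$ have no non-zero element in their common kernel.
\begin{proof}
Such an element can be written as $\sum_{\alpha=1}^q y^{(\alpha)} \otimes z^{(\alpha)}$ with $q \geq 1$, where the $y^{(\alpha)}$ are linearly independent over $k$, and so are the $z^{(\alpha)}$. Taking coefficients, we obtain
\begin{equation} \label{eq:Coefficients} \sum_{i,j} (E_l)_{ij} \sum_{\alpha=1}^q y^{(\alpha)}_i(g) \, z^{(\alpha)}_j(h) = 0 \quad \text{for all } g, h \in G \text{ and } 1 \leq l \leq m. \end{equation}
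The coefficients of all these series generate a countable subfield of $k$, which we embed into $\C$. This preserves \eqref{eq:Coefficients}, the equations defining $C$ and $C'$, and the linear independence. We may therefore assume that $k = \C$.

Let $V = \C^q$. For $g, h \in G$, define $u(g) \in \C^N \otimes V$ and $u'(h) \in \C^N \otimes V^*$ by
\[ u(g)_i = \big( y^{(\alpha)}_i(g) \big)_\alpha \quad \text{and} \quad u'(h)_j(w) = \sum_\alpha w_\alpha z^{(\alpha)}_j(h). \]
Let $U$ be spanned by the $u(g)$, and $U'$ by the $u'(h)$. Since row rank equals column rank, $\dim U$ is the dimension of the span of all entries $y^{(\alpha)}_i$. By Lemma~\ref{lemma:Spread}, it is at least $rq$.

Likewise, for $W \subseteq V$, the image of $U'$ in $\C^N \otimes W^*$ has the same dimension as the span of the entries of the vectors $\sum_\alpha w_\alpha z^{(\alpha)}$ with $w \in W$. This is at least $r \dim W$, again by Lemma~\ref{lemma:Spread}. Now Lemma~\ref{lemma:Mixing} contradicts \eqref{eq:Coefficients}.
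\end{proof}
\end{lemma}

We use Cohn's theorem that the tensor ring $\bigoplus_{n \geq 0} B^{\otimes n}$ of any bimodule $B$ over a division ring embeds into a division ring. Indeed, it has a weak algorithm, so it is a fir and has a universal field of fractions \cite[Sections~2.4, 2.6 and~7.5]{Coh06}.

\begin{proposition} \label{prop:LowRank}
Let $E_0, \dots, E_m \in \Mat_N(\Q)$ be such that $E_1, \dots, E_m$ are $\lambda$-mixing, and let $r$ be an integer with $\lambda N < r \leq N$. Then there is a division $k$-algebra $D$, generated by elements $x_0 = 1, x_1, \dots, x_m$, such that $\rk_D E(x) \leq 2r$.
\begin{proof}
Let $B$ be the cokernel of the bimodule homomorphism
\[ (\psi_0, \dots, \psi_m) \colon C \otimes_k C' \to (D_0 \otimes_k D_0)^{m+1}. \]
Let $\eta_l \in B$ be the class of the element with $1 \otimes 1$ in position $l$ and zeros elsewhere. By Lemma~\ref{lemma:Injective}, the image of this homomorphism contains no non-zero element supported in position $0$. Hence $\eta_0 \neq 0$.

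Let $D_1$ be a division ring containing the tensor ring of $B$ over $D_0$ and generated by it. Since $k$ is central in the tensor ring, $D_1$ is a $k$-algebra. By the construction of $B$, we have
\[ y \, E(\eta) \, z = 0 \quad \text{in } D_1, \text{ for all } y \in C \text{ and } z \in C'. \]
Take $N - r$ vectors of $C$ independent over $D_0$ as the rows of a matrix $P$, and $N - r$ independent vectors of $C'$ as the columns of a matrix $P'$. Then $P E(\eta) P' = 0$, and Sylvester's inequality gives
\[ 0 \geq \rk P + \rk E(\eta) + \rk P' - 2N = \rk E(\eta) - 2r. \]
Put $x_l = \eta_l \eta_0^{-1}$. Then $E(x) = E(\eta) \eta_0^{-1}$ has rank at most $2r$, and we take for $D$ the division $k$-subalgebra of $D_1$ generated by the $x_l$.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:Pencil}]
Put $\lambda = \varepsilon/4$ and let $m$ be as in Lemma~\ref{lemma:ExistenceMixing}. For this $m$, choose $p$ and $S$ as in Section~\ref{section:Fields}. Then choose $N \geq \max \{ 4|S|, 4/\varepsilon \}$ such that there is a $\lambda$-mixing $m$-tuple in $\Mat_N(\R)$.

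Each of the sets $H_l + p \Mat_N(\Z_{(p)})$ is dense in $\Mat_N(\R)$, and being $\lambda$-mixing is an open condition. So there is a $\lambda$-mixing tuple $E_1, \dots, E_m$ in $\Mat_N(\Z_{(p)})$ with $E_l \equiv H_l \pmod p$. Put $E_0 = H_0$.

Now (1) holds by Proposition~\ref{prop:FieldBound}. For (2), apply Proposition~\ref{prop:LowRank} with $r = \lfloor \lambda N \rfloor + 1$, noting that $2r \leq \varepsilon N/2 + 2 \leq \varepsilon N$.
\end{proof}

For the rest of the paper, we fix the data of Theorem~\ref{thm:Pencil} for $\varepsilon = 1/5$, with $D$ generated by $x_1, \dots, x_m$ and with $x_0 = 1$. Then \eqref{eq:Inequality} and \eqref{eq:Violation} hold for $c = N/4$. Proposition~\ref{prop:NotSofic} yields the first assertion of the Main Theorem.

\begin{theorem} \label{thm:NonSofic}
The finitely generated division $k$-algebra $D$ is not linear sofic over any field of characteristic zero. \qed
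\end{theorem}

\begin{example}
Let $n = \lfloor N/5 \rfloor$. Consider the $k$-algebra generated by $X_1, \dots, X_m$ and the entries of an $N \times n$ matrix $P$ and an $n \times N$ matrix $P'$, subject to the $N^2$ relations
\[ E_0 + E_1 X_1 + \dots + E_m X_m = P P'. \]
This finitely presented algebra has a homomorphism to $D$. By \eqref{eq:Inequality}, it has no unital homomorphism to any rank ultraproduct of matrix algebras in characteristic zero.
\end{example}

\section{Tame and wild algebras} \label{section:Wild}

Consider $D$ as a left module over the free algebra $k\langle X_1, \dots, X_m \rangle$, with $X_l$ acting as $x_l$. The elements of $D$ whose left multiplication commutes with a given endomorphism of this module form a division subalgebra containing the $x_l$, hence all of $D$. So the endomorphisms are exactly the right multiplications by elements of $D$.

\begin{theorem} \label{thm:WildQuivers}
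Let $Q$ be a wild acyclic quiver. Then $kQ$ has a generic module whose rank function is not approximable.
\begin{proof}
Let $\Theta$ be the Kronecker quiver with $m+1$ arrows. Let $V$ be its representation with $D$ at both vertices and with the left multiplications by $x_0, \dots, x_m$ as maps. By the above, its endomorphism ring is $D$, acting on the right.

Wild path algebras are strictly wild, so there is a full exact embedding $F \colon \mods k\Theta \to \mods kQ$, see \cite{Bre74,Rin76} and compare \cite[Section~6]{Eck18}. It is given by tensoring with a finite dimensional bimodule, and thus extends to all modules. Write $V$ as the directed union of its finite dimensional submodules $V_i$. Then
\[ \End(FV) = \varprojlim_i \varinjlim_j \Hom(FV_i, FV_j) = \varprojlim_i \varinjlim_j \Hom(V_i, V_j) = \End(V). \]
Hence $FV$ is indecomposable. It is a $kQ$-$D$-bimodule of finite dimension over $D$, so Proposition~\ref{prop:NotApproximable} applies.
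\end{proof}
\end{theorem}

The next theorem completes the proof of the Main Theorem. We count algebras of finite representation type as tame.

\begin{theorem} \label{thm:TameWild}
Let $k$ be algebraically closed of characteristic zero, and $A$ a finite dimensional $k$-algebra. Then $A$ is tame if and only if the rank function of every generic $A$-module is approximable.
\begin{proof}
For tame $A$, this is immediate from Crawley-Boevey's description of the generic modules \cite[Section~5]{CB91}. Each of them has the form $M = B \otimes_R k(t)$, where $R = k[t, f^{-1}]$ and $B$ is an $A$-$R$-bimodule which is free of finite rank over $R$. A matrix over $R$ has the same rank over $k(t)$ as it has at all but finitely many points $t = a$. So on any finite set of matrices over $A$, the function $\rk_M$ agrees with the rank function of $B/B(t-a)$ for a suitable $a \in k$.

Now assume that $A$ is not tame. We use Drozd's theorem in its form for arbitrary modules, see \cite[Section~4]{CB91} and \cite[Sections~22 and~27]{BSZ09}. It provides an $A$-$k\langle X, Y \rangle$-bimodule, free of finite rank on the right, whose tensor functor preserves indecomposability of all $k\langle X, Y \rangle$-modules. Compose it with the full embedding of the modules over $k\langle X_1, \dots, X_m \rangle$ into those over $k\langle X, Y \rangle$ from \cite{Bre74}, which is also given by a bimodule free of finite rank. The image of the indecomposable module $D$ is an indecomposable $A$-module, and it is an $A$-$D$-bimodule of finite dimension over $D$. By Proposition~\ref{prop:NotApproximable}, it is generic and its rank function is not approximable.
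\end{proof}
\end{theorem}

\begin{remark}
The characteristic of $k$ is used twice. Proposition~\ref{prop:FieldBound} needs a non-trivial valuation on the field containing the entries of the $E_l$, and algebraic extensions of a finite field have none. Lemma~\ref{lemma:Mixing} relies on Hermitian inner products. The questions of \cite{Ele17} over finite fields remain open.
\end{remark}

\end{document}
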